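# The critical case of fixation in Ξ-Wright–Fisher processes with frequency-dependent selection

Claude

*Autonomous unpublished manuscript*

**Abstract.** González Casanova and Spanò stated that, for admissible Ξ, the weak allele dies out almost surely if and only if the selection rate is at least an explicit critical value. We give necessary and sufficient conditions for fixation for every Ξ, and we classify the ancestral process as positive recurrent, null recurrent or transient. All three behaviours occur at the critical value, so the earlier statement fails there. We determine exactly which selection mechanisms satisfy it for all Ξ.

## 1. Introduction

### The model

Let $\nabla=\{z_1\ge z_2\ge\dots\ge0:\ |z|:=\sum_i z_i\le1\}$. Let $\Xi$ be a nonzero finite measure on $\nabla$ with no atom at $0$, and put
$$\nu(dz)=\frac{\Xi(dz)}{\sum_i z_i^2},\qquad \xi(z)=-\log(1-|z|),\qquad m=\int\xi\,d\nu\in(0,\infty].$$
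The *Λ-case* is the case where $z_2=0$ almost everywhere. Let $\kappa>0$, and let $K$ be a random variable in $\{1,2,\dots\}$ with $\beta=EK<\infty$. Write $\bar\pi_k=P(K\ge k)$.

The frequency $X$ of the weak allele has generator
$$\mathcal A\varphi(x)=\kappa(Ex^{K+1}-x)\varphi'(x)+\int E\Big[\varphi\Big((1-|z|)x+\sum_i z_iB_i\Big)-\varphi(x)\Big]\nu(dz),$$
where the $B_i$ are independent Bernoulli$(x)$ variables.

Given $z$, throw $n$ balls independently. Each falls in box $i$ with probability $z_i$, and in a private box of its own with probability $1-|z|$. Let $N_n$ be the number of occupied boxes, and $S_n$ the number of balls that are alone in their box. The ancestral process $D$ is the non-explosive chain on $\{1,2,\dots\}$ with generator
$$LF(n)=\kappa n\,E[F(n+K)-F(n)]-\int E[F(n)-F(N_n)]\,d\nu .$$
State $1$ is accessible from every state. If $m<\infty$, then $D$ is irreducible. If $m=\infty$, "positive recurrent" means that state $1$ is positive recurrent and is reached almost surely.

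From [8, Section 3] we use only the construction of $X$ by a stochastic equation and the duality $E_xX_t^n=E_nx^{D_t}$. The bounded supermartingale $X$ has a limit $X_\infty$, and duality gives the following dichotomy for $0<x<1$.

- If $D$ is positive recurrent with stationary law $\mu$, then $X_\infty\in\{0,1\}$ and $P_x(X_\infty=1)=\sum_j\mu_jx^j>0$.
- Otherwise $X_\infty=0$ almost surely. We then say that *extinction is certain*.

### Previous results

In the Λ-case with $K\equiv1$, Foucart [5] proved positive recurrence for $\kappa<m$ and transience for $\kappa>m$. Griffiths [10] obtained the same threshold, with certain extinction at $\kappa=m$.

The main theorem of González Casanova and Spanò [8, Theorem 4.6] assumes $m<\infty$ and an "admissibility" condition on the decay of the $z_i$. It states that
$$\text{extinction is certain}\iff\kappa\beta\ge m. \tag{1}$$
(For a probability measure $\Xi$, integrating out their auxiliary variable shows that their $\kappa^*$ equals $m/\beta$.)

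Later work extended the Λ-case in several directions. The paper [9] finds the threshold in a random environment and repairs an interchange of limits in [10]. Polynomial selection below the threshold is treated in [2], and with several types in [12]. Cordero, Hummel and Véchambre [3] classify the boundaries for $C^1$ selection when $\int|z|\,d\nu<\infty$, explicitly excluding the critical case. Foucart and Zhou [6] study $\beta=\infty$, which lies outside both [8] and this paper. I know of no earlier classification at $\kappa\beta=m$.

### New results

Put
$$r_n=\kappa E[K\wedge n],\qquad Q_{n,j}=\int P(N_n\le j)\,d\nu\quad(1\le j<n).$$
Define positive sequences by $f_1=g_1=1$ and
$$nr_nf_n=\sum_{j<n}Q_{n,j}f_j,\qquad nr_ng_n=1+\sum_{j<n}Q_{n,j}g_j\qquad(n\ge2). \tag{2}$$

**Theorem 1 (complete classification).** *For every $\Xi$, $\kappa$ and $K$ as above:*

1. *$D$ is positive recurrent if $\kappa\beta<m$, and transient if $\kappa\beta>m$.*
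2. *Let $\kappa\beta=m$. Then $D$ is transient if and only if $\sum_n f_n<\infty$. It is positive recurrent if and only if $\sup_n g_n/f_n<\infty$.*

Part 1 removes admissibility away from the critical value. The main content is part 2, which the next two theorems complement with explicit tests. Set
$$\xi_n(z)=-\log\Big(1-\sum_i(z_i-1/n)^+\Big),\qquad m_n=\int\xi_n\,d\nu .$$
Then $\xi_n\uparrow\xi$ and $\xi_n\le\log n$. If $m<\infty$, then for all large $n$ there is a unique real $\lambda_n$ such that
$$\Psi_n(\lambda_n)=r_n,\qquad\text{where }\ \Psi_n(\lambda)=\int\!\!\int_0^{\xi_n}e^{-\lambda u}\,du\,d\nu .$$
Put $\lambda_n=0$ for the remaining $n$, and let $s_n=\exp\sum_{j\le n}\lambda_j/j$.

**Theorem 2 (series test).** *Let $\kappa\beta=m$, and suppose $\int(e^{\eta\xi}-1)\,d\nu<\infty$ for some $\eta>0$. Then*
$$D\text{ is positive recurrent}\iff\sum_n\frac1{ns_n}<\infty,\qquad D\text{ is transient}\iff\sum_n\frac{s_n}n<\infty .$$
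*Moreover $\lambda_n=(2/v+o(1))(m_n-r_n)$, where $v=\int\xi^2d\nu$.*

The next test needs no moment assumption beyond $m<\infty$. Let $I_1,I_2,\dots$ be independent with density $\nu(\xi>u)/m$ on $(0,\infty)$. Define
$$W(x)=\frac1m\sum_{j\ge0}P(I_1+\dots+I_j\le x),\qquad x\in\mathbb R,$$
$$\theta_n=\kappa E(K-n)^+\,W(\log n)-\int\!\!\int_{\xi_n}^{\xi}W(\log n-u)\,du\,d\nu .$$

**Theorem 3 (a second threshold).** *Let $\kappa\beta=m$. If $\liminf\theta_n>1$, then $D$ is positive recurrent. If $\limsup\theta_n<1$, then extinction is certain.*

**Theorem 4 (when (1) is true).** *Fix the law of $K$. The equivalence (1) holds for all $\Xi$ and $\kappa$ if and only if*
$$\liminf_{n\to\infty}\frac{E[K\log(K\wedge n)]}{\log\log n}=0. \tag{3}$$
*If (3) fails, then (1) fails for $\Xi=\delta_{(p,0,0,\dots)}$ and $\kappa=m/\beta$, for every sufficiently small $p>0$. If the ratio in (3) tends to infinity, this happens for every $p\in(0,1)$.*

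In particular, $E[K\log K]<\infty$ implies (1) for every $\Xi$.

**Examples at $\kappa\beta=m$.**

- *Positive recurrence.* Take $\Xi=\delta_{(1/2,0,\dots)}$ and $P(K=k)\propto k^{-2}(\log(k+1))^{-3/2}$. All hypotheses of [8, Theorem 4.6] hold. Since $E[K\log(K\wedge n)]\asymp\sqrt{\log n}$, the weak allele fixes with positive probability, contrary to (1).
- *Null recurrence.* In the Λ-case with $K\equiv1$,
$$r_n-m_n=\int\log\Big(1+\frac{z\wedge n^{-1}}{1-z}\Big)\frac{\Lambda(dz)}{z^2}.$$
For a Beta measure $\Lambda$ with $m<\infty$, this is $O(n^{-c})$ for some $c>0$. By Theorem 2, $D$ is null recurrent.
- *Transience.* Let $K\equiv1$, and let $\Lambda$ have density $(\log(1/z))^{-3/2}$ on $(0,1/2)$. Then $r_n-m_n\asymp(\log n)^{-1/2}$, and $D$ is transient by Theorem 2.

**Ideas used.** At criticality, $\log D$ resembles a centred Lévy process with a vanishing drift. This is a problem of Lamperti's type [14]; see [4, 7] for Lyapunov methods in that setting. Logarithmic test functions for coalescents come from [11, 5], and approximation by a subordinator with a drift correction appears in [13]. The recursion (2) is the classical one for single-birth chains [1]. Thus Theorem 1(2) says that replacing all branching by jumps $n\to n+1$ at rate $nr_n$ does not change the type of $D$.

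Throughout, $c$ and $C$ denote positive constants that may change from line to line.

## 2. Proof of Theorem 1(1)

The number of private balls is at most $S_n\le N_n$, and $EN_n/n\le1-|z|+\sum_i(z_i\wedge n^{-1})$. Hence, for each $z$,
$$S_n/n\to1-|z|\quad\text{and}\quad N_n/n\to1-|z|\quad\text{in probability.} \tag{4}$$
By Fatou's lemma, $\limsup_n(L\log)(n)\le\kappa\beta-m$. If $\kappa\beta<m$, Foster's criterion gives positive recurrence.

Now let $\kappa\beta>m$. Realise $D$ as a system of lines driven by a Poisson process of events $(t,z)$ with intensity $dt\,\nu(dz)$. Mark one initial line, and let offspring inherit marks. Remove the mark of any line that falls in a non-private box. Marked lines never merge, so their number $\tilde D$ is at most $D$.

Given the Poisson process, marked lines evolve independently. So $(\tilde D_j)_{j=0,1,\dots}$ is a branching process in an i.i.d. environment. Let $\Sigma$ be the sum of $\xi(z)$ over the events in $[0,1]$, so that $E\Sigma=m$. The conditional offspring mean is $M=e^{\kappa\beta-\Sigma}$. The conditional probability $p_0$ of no offspring satisfies $1-p_0\ge e^{-\Sigma}$.

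The Smith–Wilkinson theorem [15] gives survival with positive probability when $E|\log M|<\infty$, $E\log M>0$ and $E|\log(1-p_0)|<\infty$. All three conditions hold. Since $0$ is accessible from every state, $\tilde D_j\to\infty$ on survival. Thus the skeleton $(D_j)$ is transient, and so is $D$. ∎

**From now on, $\kappa\beta=m<\infty$.** In particular $|z|<1$ almost everywhere, $\int|z|\,d\nu<\infty$, and $\kappa\le r_n\uparrow m$.

## 3. Estimates for the generator

Call a nonnegative sequence $\varepsilon=(\varepsilon_n)$ *negligible* if
$$\|\varepsilon\|:=\sum_{l\ge0}\ \max_{2^l\le n<2^{l+1}}\varepsilon_n<\infty .$$
This norm satisfies the triangle inequality for sums and integrals. With $\psi(y)=\min(y,1/y)^{1/2}$, summing two geometric series gives
$$\sup_{y>0}\|(\psi(ny))_n\|<\infty. \tag{5}$$

For a locally bounded Borel function $w\ge0$ on $[1,\infty)$, put $F_w(t)=\int_1^tw(s)\,ds/s$. Then $\mathsf Tw:=LF_w=\mathsf Uw-\mathsf Vw$, where
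$$\mathsf Uw(n)=\kappa\sum_{k\ge1}\bar\pi_k\int_{n+k-1}^{n+k}\frac nt\,w(t)\,dt,\qquad \mathsf Vw(n)=\int_1^nQ_{n,\lfloor t\rfloor}\,w(t)\frac{dt}t .$$
Call $w$ *regular* if it is positive and, for all large integers $n$,

- **(R1)** $w(t)\ge c\,w(n)$ for $n/2\le t\le n$;
- **(R2)** $|w(t)/w(n)-1|\le C\big((|t-n|+1)/n\big)^{1/2}$ for $t\ge n/2$.

Note that (R2) implies $w(t)\le Cw(n)(t/n)^{1/2}$ for $t\ge n/2$.

**Lemma 5.** *If $w$ is regular, there is a negligible $\varepsilon$ with $|\mathsf Uw(n)-r_nw(n)|\le\varepsilon_nw(n)$.*

*Proof.* Let $n$ be large and $t\in[n+k-1,n+k]$. By (R2),
$$\Big|\frac{n\,w(t)}{t\,w(n)}-\mathbf 1_{k\le n}\Big|\le C\psi(n/k).$$
Since $r_n=\kappa\sum_{k\le n}\bar\pi_k$, we may take $\varepsilon_n=C\sum_k\bar\pi_k\psi(n/k)$. This is negligible by (5), because $\sum_k\bar\pi_k=\beta$. ∎

For the coalescent part we compare $N_n$ with $q_n$, where
$$q_t=t(1-|z|)+\sum_i\min(tz_i,1).$$
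Thus $q_n=ne^{-\xi_n}\in[1,n]$. Put
$$Z_n=|\log(N_n/q_n)|,\qquad \Delta_n(z)=E[e^{Z_n/2}-1].$$

**Lemma 6.** *There is an absolute constant $C$ such that $\sup_n\Delta_n(z)\le C$ and $\|\Delta(z)\|\le C\xi(z)$ whenever $|z|<1$.*

*Proof.* We have $EN_n=n(1-|z|)+\sum_i(1-(1-z_i)^n)$. Comparing term by term gives
$$0.6\,q_n\le EN_n\le q_n,\qquad q_n-EN_n\le J_n,\qquad\text{where } J_t=\sum_i\min(tz_i,1)^2\le q_t .$$

Removing one ball lowers $N_n$ by the indicator that this ball is alone. That event has probability $p=ES_n/n\ge1-|z|$. The Efron–Stein inequality therefore gives
$$\operatorname{Var}N_n\le np(1-p)\le q_n|z| .$$
By Chebyshev's inequality, $P(N_n<q_n/2)\le100|z|/q_n$. On this event $e^{Z_n/2}\le\sqrt{q_n}$. Off it, $e^{Z_n/2}-1\le|N_n-q_n|/q_n$. Hence
$$\Delta_n\le \frac{E|N_n-q_n|}{q_n}+\frac{100|z|}{\sqrt{q_n}}. \tag{6}$$

*Case $|z|\le1/2$.* Let $M_i$ be the number of balls in box $i$. Then
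$$q_n-N_n=\sum_i\big[(M_i-1)^+-(nz_i-1)^+\big].$$
The $i$th term has $L^1$ norm at most $\sqrt{nz_i}$. If $nz_i\le1$, its $L^1$ norm is also at most $E[M_i(M_i-1)]\le(nz_i)^2$. So in all cases the norm is at most $nz_i\psi(nz_i)$. Since $q_n\ge n/2$, (6) gives
$$\Delta_n\le2\sum_iz_i\psi(nz_i)+C|z|n^{-1/2}.$$
By (5), $\|\Delta\|\le C|z|$, which proves both claims.

*Case $|z|>1/2$.* Now (6) gives $\Delta_n\le J_n/q_n+101q_n^{-1/2}\le102$. Since $q_n\ge\max(1,ne^{-\xi})$, we have $\|(q_n^{-1/2})\|\le C(1+\xi)\le C\xi$.

Let $\Theta(t)=1-|z|+\sum_iz_i/(1+tz_i)$. Then $t\Theta(t)\le q_t$ and $-t^2\Theta'(t)\ge J_t/4$, so
$$\int_0^\infty\frac{J_t}{q_t}\frac{dt}t\le4\log\frac{\Theta(0)}{\Theta(\infty)}=4\xi .$$
For $n\le t\le4n$ we have $J_n/q_n\le4J_t/q_t$. Comparing the dyadic block $[2^l,2^{l+1})$ with the integral over $[2^{l+1},2^{l+2}]$ gives $\|(J_n/q_n)\|\le C\xi$. ∎

## 4. Lyapunov tests that tolerate negligible errors

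We use the following standard criteria. In each, $F\ge0$ is nondecreasing, $LF$ is finite everywhere, and the inequality for $LF$ is required only for $n>n_*$.

- **(L1)** If $LF\le-c$, then $D$ is positive recurrent.
- **(L2)** If $LF\le0$ and $F\to\infty$, then $D$ is recurrent.
- **(L3)** If $LF\ge0$ and $F$ is bounded and strictly increasing, then $D$ is transient.
- **(L4)** If $LF\ge-\delta$ with $\delta>0$ and $F$ is bounded, then $\delta E_n\tau\ge F(n)-F(n_*)$ for $n>n_*$. Here $\tau$ is the hitting time of $\{1,\dots,n_*\}$.

All four follow from Dynkin's formula and optional stopping.

For a monotone function $H$, define
$$G_{w,H}(n)=\mathsf V\big(w\,|H-H(n)|\big)(n),\qquad \Gamma_{w,H}(n)=G_{w,H}(n)+\mathsf U\big(w\,|H-H(n)|\big)(n).$$
For regular $w$ and bounded monotone $H\ge0$,
$$\mathsf T(wH)(n)=H(n)\,\mathsf Tw(n)\pm\Gamma_{w,H}(n), \tag{7}$$
with $+$ if $H$ is nondecreasing and $-$ if $H$ is nonincreasing.

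Fix $1/2<a<b<1$ with $\nu(1-|z|<a)>0$. By (4) and Fatou's lemma, $Q_{n,\lfloor an\rfloor}\ge c$ for large $n$. If $w$ satisfies (R1), restricting the integral to $[an,bn]$ gives
$$G_{w,H}(n)\ge c\,w(n)\,|H(n)-H(bn)|\quad\text{for large }n, \tag{8}$$
where $c$ does not depend on $H$.

**Lemma 7.** *Let $w$ satisfy (R1), and let $\varepsilon$ be negligible. There are a nondecreasing $h_+$ and a nonincreasing $h_-$, both bounded between positive constants, such that*
$$G_{w,h_\pm}(n)\ge\varepsilon_nw(n)h_\pm(n)\quad\text{for large }n.$$

*Proof.* Let $\bar\varepsilon_l$ be the maximum of $\varepsilon$ on $[2^l,2^{l+1})$, and put
$$\hat\varepsilon(t)=\sum_l\bar\varepsilon_l\min(t2^{-l},2^l/t).$$
Then $\int_1^\infty\hat\varepsilon(t)\,dt/t<\infty$, and $\hat\varepsilon\ge\varepsilon_n/2$ on $[n/2,n]$. Set $h_\pm(t)=\exp(\pm A\int_1^t\hat\varepsilon(s)\,ds/s)$. Since $h_\pm(bn)/h_\pm(n)\to1$, for large $n$ we have
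$$|h_\pm(n)-h_\pm(bn)|\ge\tfrac14A\log(1/b)\,\varepsilon_nh_\pm(n).$$
Apply (8) with $A$ large. ∎

**Proposition 8.** *Let $w$ be regular, $\varepsilon$ negligible, and $H\ge0$ nondecreasing. The inequalities below are required only for large $n$.*

*(a) If $\mathsf Tw\le\varepsilon w-c$, then $D$ is positive recurrent.*

*(b) Suppose $\mathsf Tw\le\varepsilon w$. If $F_w(\infty)=\infty$, then $D$ is recurrent. If $H$ is bounded and $\liminf G_{w,H}>0$, then $D$ is positive recurrent.*

*(c) Suppose $\mathsf Tw\ge-\varepsilon w$. If $F_w(\infty)<\infty$, then $D$ is transient. If $H$ is unbounded and $G_{w,H}$ is bounded, then $D$ is not positive recurrent.*

*Proof.* Put $w_\pm=wh_\pm$. By (7) and Lemma 7, for large $n$,
$$\mathsf Tw_-\le h_-\,(\mathsf Tw-\varepsilon w),\qquad \mathsf Tw_+\ge h_+\,(\mathsf Tw+\varepsilon w).$$
Part (a) and the first claims of (b) and (c) now follow from (L1)–(L3). For the second claim of (b), (7) gives
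$$\mathsf T\big(w_-\,(H(\infty)-H)\big)\le-\Gamma_{w_-,H}\le-c\,G_{w,H},$$
so (L1) applies.

For the second claim of (c), we first show that $\Gamma_{w,H}(n)\le C$ for large $n$. By (8), $H(n)-H(bn)\le C/w(n)$ for large $n$. Put $n_0=n$ and $n_{i+1}=\lfloor n_i/b\rfloor$. Then $bn_{i+1}\le n_i$, and $n_{i+1}\ge b^{-1/2}n_i$ if $n$ is large. For $t\in[n_i,n_{i+1}]$, (R2) gives
$$w(t)\,(H(t)-H(n))\le C\sum_{j=1}^{i+1}\frac{w(t)}{w(n_j)}\le C\sum_{j\ge1}(t/n_j)^{1/2}\le C(t/n)^{1/2}.$$
So the $\mathsf U$ term of $\Gamma_{w,H}(n)$ is at most $C\kappa\beta$, as required.

Now let $\chi_R=(1-H/R)^+$. Its increments are at most $1/R$ times those of $H$ in absolute value. By (7), $\mathsf T(w_+\chi_R)(n)\ge-C/R$ for $n>n_*$, where $C$ and $n_*$ do not depend on $R$. Since $H$ is unbounded, $F_{w_+\chi_R}$ is bounded. By (L4),
$$E_{n_*+1}\tau\ge\frac RC\int_{n_*}^{n_*+1}w_+(t)\chi_R(t)\frac{dt}t .$$
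The right side tends to infinity with $R$. So $D$ is not positive recurrent. ∎

## 5. Proof of Theorem 1(2)

Put
$$w(t)=tf_{\lfloor t\rfloor},\qquad H(t)=g_{\lfloor t\rfloor}/f_{\lfloor t\rfloor},\qquad w_n=w(n).$$
Then $F_w(\infty)=\sum_nf_n$. By (2), for $n\ge2$,
$$\mathsf Vw(n)=r_nw_n,\qquad G_{w,H}(n)=H(n)\,nr_nf_n-(nr_ng_n-1)=1 .$$
It suffices to show that $H$ is nondecreasing and $w$ is regular. Indeed, Lemma 5 then gives $|\mathsf Tw|\le\varepsilon w$ with $\varepsilon$ negligible, and Proposition 8(b),(c) give both equivalences.

**Step 1: $H$ is nondecreasing.** Let $y$ be $f$ or $g$, put $y_0=0$, and let $F(n)=\sum_{j<n}y_j$. Then
$$\sum_{j<n}Q_{n,j}y_j=\int E[F(n)-F(N_n)]\,d\nu .$$
The difference $N_n-N_{n-1}$ is the indicator that ball $n$ is alone. By exchangeability,
$$E[F(N_n)-F(N_{n-1})]=E[y_{N_n-1}S_n/n].$$
Subtracting consecutive equations in (2) therefore gives, for $n\ge3$,
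$$nr_ny_n-(n-1)r_{n-1}y_{n-1}=\int E\Big[y_{n-1}-\frac{S_n}ny_{N_n-1}\Big]d\nu . \tag{9}$$
The integral converges, because the bracket vanishes when $N_n=n$.

Subtract $H(n-1)$ times (9) for $f$ from (9) for $g$:
$$nr_nf_n\,(H(n)-H(n-1))=\int E\Big[\frac{S_n}nf_{N_n-1}\big(H(n-1)-H(N_n-1)\big);\,N_n\ge2\Big]d\nu .$$
Since $H(2)>H(1)$, induction shows that $H$ is nondecreasing.

**Step 2: upper bound on $w_n/w_{n-1}$.** Put $w_0=0$. Let
$$\omega_n=\frac{(n-1)S_n}{n(N_n-1)}\ \text{ if }N_n\ge2,\qquad \omega_n=0\ \text{ if }N_n=1 .$$
We have $\omega_n\le1$, since $S_n\le N_n-1$ unless $N_n=n$. For $y=f$, (9) reads
$$(n-1)(r_nw_n-r_{n-1}w_{n-1})=\int E[w_{n-1}-\omega_nw_{N_n-1}]\,d\nu . \tag{10}$$
Let $\rho_n=(n-1)(w_n/w_{n-1}-1)$ for $n\ge2$. Since $r_n\ge r_{n-1}$, (10) gives
$$r_n\rho_n\le\int E\big[1-\omega_nw_{N_n-1}/w_{n-1}\big]\,d\nu . \tag{11}$$

By dominated convergence, $\int(1-e^{-M\xi})\,d\nu=o(M)$ as $M\to\infty$. Choose $M\ge\max(1,\rho_2)$ such that this integral is at most $\kappa M$.

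Suppose $\rho_j\le M$ for $2\le j<n$. Then $w_j/w_{j-1}\le(j/(j-1))^M$ for these $j$, so
$$\omega_n\frac{w_{N_n-1}}{w_{n-1}}\ge\omega_n\Big(\frac{N_n-1}{n-1}\Big)^M\ge(S_n/n)^M .$$
By Jensen's inequality, the expectation in (11) is at most $1-e^{-M\xi}$. Hence $\rho_n\le M$. By induction this holds for all $n$, which proves (R1).

Next we show that $\bar\rho:=\limsup\rho_n\le0$. Suppose $\bar\rho>0$. By (4), for almost every $z$ we have $\omega_n\to1$ and $N_n/n\to e^{-\xi}$ in probability. For any $\gamma>\bar\rho$,
$$\log\frac{w_{n-1}}{w_{N_n-1}}\le\gamma\sum_{j=N_n}^{n-1}\frac1{j-1}$$
once $N_n$ is large. So the expectation in (11) has upper limit at most $1-e^{-\bar\rho\xi}$. The reverse Fatou lemma, with majorant $1-e^{-M\xi}$, gives
$$m\bar\rho\le\int(1-e^{-\bar\rho\xi})\,d\nu<m\bar\rho,$$
a contradiction. Consequently
$$w_n/w_{n-1}\le(n/(n-1))^{1/2}\quad\text{for large }n. \tag{12}$$

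**Step 3: lower bound on $w_n/w_{n-1}$.** Put $\sigma_1=0$ and, for $n\ge2$,
$$\sigma_n=(w_{n-1}-w_n)/f_n=n(w_{n-1}/w_n-1).$$
By (2), $P_{n,j}=Q_{n,j}f_j/(r_nw_n)$, $j<n$, is a probability vector. Since $0\le\omega_n\le1$,
$$\omega_nw_{N_n-1}-w_{n-1}\le\sum_{j=N_n}^{n-1}\sigma_j^+f_j .$$
Also $r_n-r_{n-1}=\kappa\bar\pi_n\le r_n\bar\pi_n$. So (10) gives
$$r_n(w_{n-1}-w_n)\le r_n\bar\pi_nw_{n-1}+\frac1{n-1}\sum_{j<n}Q_{n,j}f_j\sigma_j^+ .$$
Dividing by $r_nf_n$, we obtain
$$\sigma_n\le\bar\pi_n(n+\sigma_n)+\frac n{n-1}\sum_{j<n}P_{n,j}\sigma_j^+ .$$
Thus, for large $n$,
$$1+\sigma_n^+\le(1+\varepsilon_n)\sum_{j<n}P_{n,j}(1+\sigma_j^+),\qquad \varepsilon_n=C(n\bar\pi_n+1/n).$$
This $\varepsilon$ is negligible, because $\sum_l2^l\bar\pi_{2^l}<\infty$.

Lemma 7 needs only (R1), so we may apply it to $w$ and $m\varepsilon$. For large $n$ it gives
$$\sum_{j<n}P_{n,j}\,(h_+(n)-h_+(j))\ge\frac{G_{w,h_+}(n)}{r_nw_n}\ge\varepsilon_nh_+(n).$$
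Hence $(1+\varepsilon_n)\sum_jP_{n,j}h_+(j)\le h_+(n)$ for large $n$. By induction, $1+\sigma_n^+\le Ch_+(n)$ for all $n$, with $C$ chosen to cover the initial values. Therefore $w_n/w_{n-1}\ge(1+C/n)^{-1}$.

Together with (12) and $w(t)/w_{\lfloor t\rfloor}=1+O(1/t)$, this gives $|w(t)/w(n)-1|\le C(|t-n|+1)/n$ on $[n/2,2n]$. For $t\ge2n$, (12) gives $w(t)/w(n)\le C(t/n)^{1/2}$. So (R2) holds. ∎

## 6. Proof of Theorem 2

Define
$$\mathsf V^0w(n)=\int[F_w(n)-F_w(q_n)]\,d\nu=\int\!\!\int_0^{\xi_n}w(ne^{-u})\,du\,d\nu .$$
Suppose that $|\log w(t)-\log w(s)|\le\gamma|\log(t/s)|$ for all $s,t\ge1$, where $\gamma\le1/2$. Then $w$ is regular, and $|F_w(N_n)-F_w(q_n)|\le2w(q_n)(e^{Z_n/2}-1)$. Hence
$$|\mathsf Vw(n)-\mathsf V^0w(n)|\le2w(n)\int e^{\gamma\xi}\Delta_n\,d\nu . \tag{13}$$
Put $\delta=\min(\eta,1)/4$, so that $\int\xi(1+\xi)^2e^{2\delta\xi}d\nu<\infty$.

**The roots.** On $[-\delta,\delta]$, the functions $\Psi_n$ increase to a finite, strictly decreasing function $\Psi$ with $\Psi(0)=m$. Since $r_n\to m$, we have $\lambda_n\to0$. The mean value theorem and dominated convergence give
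$$m_n-r_n=\Psi_n(0)-\Psi_n(\lambda_n)=(v/2+o(1))\lambda_n,$$
which is the last assertion of the theorem.

For large $n$ we have $-\Psi_n'\ge c$ on $[-\delta,\delta]$. Therefore
$$c|\lambda_{n+1}-\lambda_n|\le|\Psi_{n+1}(\lambda_{n+1})-\Psi_{n+1}(\lambda_n)|\le(r_{n+1}-r_n)+\Psi_{n+1}(-\delta)-\Psi_n(-\delta).$$
So $\sum_n|\lambda_{n+1}-\lambda_n|<\infty$. Changing finitely many $\lambda_n$ does not affect the convergence of either series, so assume $|\lambda_n|\le\delta$ for all $n$.

**The test function.** Let $w(t)=\exp\int_1^t\lambda_{\lfloor s\rfloor}\,ds/s$. Then $w(n)\asymp s_n$, and (13) holds with $\gamma=\delta$. For $0\le u\le\log n$,
$$\Big|\frac{w(ne^{-u})}{w(n)}-e^{-\lambda_nu}\Big|\le ue^{\delta u}\,\Omega_n(u),$$
where
$$\Omega_n(u)=\sum_j|\lambda_{j+1}-\lambda_j|\,\mathbf 1\{j+1\le n\le(j+1)e^u\}.$$
Each $j$ contributes to at most $2+u/\log2$ dyadic blocks, so $\|\Omega(u)\|\le C(1+u)$. Since $\Psi_n(\lambda_n)=r_n$ for large $n$,
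$$\frac{|\mathsf Vw(n)-r_nw(n)|}{w(n)}\le\int\Big(2e^{\delta\xi}\Delta_n+\int_0^\xi ue^{\delta u}\Omega_n(u)\,du\Big)d\nu .$$
The right side is negligible by Lemma 6 and the choice of $\delta$. With Lemma 5, we get $|\mathsf Tw|\le\varepsilon w$ for a negligible $\varepsilon$.

Let $H(t)=\int_1^tds/(sw(s))$. For $t=ne^{-u}\in[1,n]$,
$$ue^{-\delta u}\le w(t)\,(H(n)-H(t))\le ue^{\delta u}\le C(n/t)^{2\delta}.$$
The lower bound, integrated over $[an,bn]$, gives $G_{w,H}(n)\ge c$ for large $n$. The upper bound, together with (13) for the function $t^{-2\delta}$, gives
$$G_{w,H}(n)\le C\int(\xi+2\Delta_n)e^{2\delta\xi}\,d\nu\le C .$$
By Proposition 8, $D$ is transient exactly when $F_w(\infty)<\infty$, and positive recurrent exactly when $H(\infty)<\infty$. These are the two series conditions. ∎

## 7. Proof of Theorem 3

The function $mW$ is a renewal function. Thus $W$ is nondecreasing and unbounded, $W(0)=1/m$, and $W(x+1)-W(x)\le W(1)$ for all real $x$. The renewal equation reads
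$$\int\!\!\int_0^\xi[W(x)-W(x-u)]\,du\,d\nu=1\qquad(x\ge0). \tag{14}$$
Let $\tilde W(x)=\int_0^1W(x+y)\,dy$. This function is Lipschitz and nondecreasing, it satisfies (14), and $0\le\tilde W-W\le W(1)$. It follows that $w(t)=\tilde W(\log t)$ is regular.

Since $w$ is nondecreasing and $N_n,q_n\le n$,
$$|\mathsf Vw(n)-\mathsf V^0w(n)|\le w(n)\int EZ_n\,d\nu\le2w(n)\int\Delta_n\,d\nu .$$
With $x=\log n$, (14) gives
$$r_nw(n)-\mathsf V^0w(n)=1-(m-r_n)\tilde W(x)+\int\!\!\int_{\xi_n}^\xi\tilde W(x-u)\,du\,d\nu .$$
Here $m-r_n=\kappa E(K-n)^+$. Replacing $\tilde W$ by $W$ changes the right side by at most $W(1)(2m-r_n-m_n)$, which tends to $0$. By Lemmas 5 and 6,
$$|\mathsf Tw(n)-(1-\theta_n)|\le\varepsilon_nw(n)+o(1)$$
with $\varepsilon$ negligible. If $\liminf\theta_n>1$, Proposition 8(a) gives positive recurrence.

If $\limsup\theta_n<1$, then $\mathsf Tw\ge-\varepsilon w$ for large $n$. Take $H=\log(mw)$, which is nonnegative, nondecreasing and unbounded. By Proposition 8(c), it remains to bound $G_{w,H}$.

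For $t\le n$ we have $w(t)(H(n)-H(t))\le w(n)-w(t)$. Put
$$\phi(s)=\int_0^s[\tilde W(x)-\tilde W(x-u)]\,du .$$
Then $0\le\phi'(s)\le Cs$, and $\int\phi(\xi)\,d\nu=1$ by (14). Since $\log(n/N_n)\le\xi+Z_n$,
$$G_{w,H}(n)\le\int E\phi(\xi+Z_n)\,d\nu\le1+C\int E[\xi Z_n+Z_n^2]\,d\nu\le1+C\int(1+\xi)\Delta_n\,d\nu .$$
By Lemma 6, $\Delta_n\le C\min(1,\xi)$. Hence $G_{w,H}\le1+Cm$. ∎

## 8. Proof of Theorem 4

By Theorem 1(1), only the case $\kappa\beta=m$ is in question.

**Necessity of (3).** Suppose (3) fails, and let $\Xi=\delta_{(p,0,\dots)}$ with $0<p<1$. Then $\xi=-\log(1-p)$, $v=m\xi$ and $m-m_n=O(1/n)$. Theorem 2 gives
$$\lambda_n=\Big(\frac2{\beta\xi}+o(1)\Big)E(K-n)^++O(1/n).$$
Moreover,
$$\sum_{j\le n}\frac{E(K-j)^+}j=E\sum_{j\le K\wedge n}\Big(\frac Kj-1\Big)=E[K\log(K\wedge n)]+O(1),$$
and this tends to infinity. So
$$\log s_n\sim\frac2{\beta\xi}\,E[K\log(K\wedge n)].$$
If $p$ is small, or if the ratio in (3) tends to infinity, then $s_n\ge(\log n)^2$ for large $n$. By Theorem 2, $D$ is positive recurrent, so (1) fails.

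**Sufficiency of (3).** Let $\Xi$ be arbitrary with $\kappa\beta=m$, and let $X_0<1$. Since $\int|z|\,d\nu<\infty$, the jumps of $X$ are locally summable. Their compensator vanishes, because each jump has conditional mean zero.

Put $\ell_t=-\log(1-X_t)$. At an event $z$, $\ell$ increases by at most $\xi(z)$. Its drift is $-m+\alpha(\ell_t)\le0$, where
$$\alpha(x)=\kappa\sum_k\bar\pi_k\big(1-(1-e^{-x})^k\big).$$
In particular, $\ell$ is finite at all times.

The function $\alpha$ decreases to $0$. By concavity in $e^{-x}$, it satisfies $\alpha(x+1)\ge\alpha(x)/e$. Also
$$\int_0^{\log n}\alpha(x)\,dx\le\kappa\sum_k\bar\pi_k\int_{1/n}^1\min(1,ky)\frac{dy}y\le m+\kappa E[K\log(K\wedge n)].$$
For $A>0$ define
$$\Phi(x)=\int_0^x\exp\Big(-A\int_0^y\alpha(u)\,du\Big)dy .$$
Since $\Phi(x)\ge x\Phi'(x)$, condition (3) implies $\Phi(\infty)=\infty$ for every $A$.

When $A\alpha(x)\le1$, we have for all $u\ge0$
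$$\frac{\Phi'(x+u)}{\Phi'(x)}\le\exp\Big(-\frac{A\alpha(x)(u\wedge1)}e\Big)\le1-\frac{A\alpha(x)(u\wedge1)}{2e}.$$
At such $x$, the generator of $\ell$ applied to $\Phi$ is at most
$$(\alpha(x)-m)\Phi'(x)+\int\!\!\int_0^\xi\Phi'(x+u)\,du\,d\nu\le\alpha(x)\Phi'(x)\Big(1-\frac A{2e}\int\!\!\int_0^\xi(u\wedge1)\,du\,d\nu\Big).$$
Choose $A$ so that the last bracket is negative, and then $x_0$ with $A\alpha(x_0)\le1$.

Stopped when $\ell$ enters $[0,x_0]$, the process $\Phi(\ell_t)$ is a nonnegative supermartingale. It is therefore almost surely bounded. So $\ell$ cannot tend to infinity while staying above $x_0$. The Markov property at integer times now gives $P(\ell_t\to\infty)=0$, that is, $P(X_\infty=1)=0$. By the dichotomy of Section 1, extinction is certain. ∎

## References

1. M.-F. Chen, *From Markov Chains to Non-Equilibrium Particle Systems*, 2nd ed., World Scientific, 2004.
2. F. Cordero, S. Hummel, E. Schertzer, General selection models: Bernstein duality and minimal ancestral structures, arXiv:1903.06731.
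3. F. Cordero, S. Hummel, G. Véchambre, Λ-Wright–Fisher processes with general selection and opposing environmental effects: fixation and coexistence, arXiv:2112.10560.
4. D. Denisov, D. Korshunov, V. Wachtel, At the edge of criticality: Markov chains with asymptotically zero drift, arXiv:1612.01592.
5. C. Foucart, The impact of selection in the Λ-Wright–Fisher model, *Electron. Commun. Probab.* 18 (2013), no. 72; erratum, 19 (2014), no. 15.
6. C. Foucart, X. Zhou, On the boundary classification of Λ-Wright–Fisher processes with frequency-dependent selection, *Ann. H. Lebesgue* 6 (2023), 493–539.
7. N. Georgiou, M. Menshikov, D. Petritis, A. Wade, Markov chains with heavy-tailed increments and asymptotically zero drift, arXiv:1806.07166.
8. A. González Casanova, D. Spanò, Duality and fixation in Ξ-Wright–Fisher processes with frequency-dependent selection, *Ann. Appl. Probab.* 28 (2018), 250–284. Statements are quoted from arXiv:1612.04947.
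9. A. González Casanova, D. Spanò, M. Wilke-Berenguer, The effective strength of selection in random environment, arXiv:1903.12121.
10. R. C. Griffiths, The Λ-Fleming–Viot process and a connection with Wright–Fisher diffusion, *Adv. Appl. Probab.* 46 (2014).
11. P. Herriger, M. Möhle, Conditions for exchangeable coalescents to come down from infinity, *ALEA* 9 (2012).
12. S. Hummel, Multi-type Λ-Wright–Fisher processes with polynomial drift: Bernstein duality, long-term behaviour, and simulation of moments, arXiv:2610.14831.
13. G. Kersting, J. Schweinsberg, A. Wakolbinger, The size of the last merger and time reversal in Λ-coalescents, arXiv:1701.00549.
14. J. Lamperti, Criteria for the recurrence or transience of stochastic process. I, *J. Math. Anal. Appl.* 1 (1960), 314–330.
15. W. L. Smith, W. E. Wilkinson, On branching processes in random environments, *Ann. Math. Statist.* 40 (1969), 814–827.
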